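# Essential Singularities of Equidimensional Meromorphic Mappings and Manifolds of Kato Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an arbitrary compact complex manifold of dimension $m\ge2$. We prove that if some meromorphic mapping from the punctured $m$-ball to $X$ does not extend to the center, then $X$ is the orbit space of a holomorphic contraction of a normal Stein space. Every such singularity is a holomorphic pull-back of the orbit map, and $\pi_1(X)$ is an extension of $\mathbb Z$ by a finite group. Hence these generalized Hopf and Kato manifolds are the only compact targets for which the equidimensional theorems of Hartogs (compact holes) and Levi (hypersurface slices) can fail.

## 1. Introduction

### 1.1. Statement of the main result

Let $X$ be a compact connected complex manifold of dimension $m\ge 2$, and let $B\subset\mathbb C^m$ be a ball centered at the origin. A meromorphic mapping $f:B\setminus\{0\}\to X$ has an *essential singularity* if it does not extend meromorphically to $B$. The projection onto a Hopf manifold is the basic example, and Kato manifolds provide further ones. In these examples $X$ consists of the orbits of a contracting germ. We shall prove that this is always so.

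A *contraction* $(Y,y,\phi)$ consists of an irreducible normal Stein space $Y$ of dimension $m$, a point $y\in Y$, and a holomorphic map $\phi:Y\to Y$ of generic rank $m$ whose iterates converge to $y$ uniformly on $Y$.

A connected infinite cyclic covering $\varpi:\hat X\to X$ has two ends. Given a generator $g$ of the deck group, we denote by $e$ the end to which $g^nx$ tends as $n\to+\infty$.

**Definition 1.** We say that $X$ is *of Kato type* if there exist such a covering, a connected open neighborhood $E$ of $e$, a contraction $(Y,y,\phi)$, a holomorphic map $\sigma:E\to Y$ and a meromorphic map $\Pi:Y\setminus\{y\}\to\hat X$ such that:

- (K1) $\Pi\circ\sigma=\mathrm{id}$, and $\sigma(x)\to y$ as $x\to e$;
- (K2) $\Pi\circ\phi=g\circ\Pi$;
- (K3) for all large $n$, the map $g^n\circ\Pi$ takes its values in $E$, and $\phi^n=\sigma\circ g^n\circ\Pi$.

We call $\pi=\varpi\circ\Pi$ the *orbit map*. By (K1) it has dense image. Denote by $I(\cdot)$ the indeterminacy set. For $a,b$ outside the countable union of proper analytic sets $\bigcup_n\phi^{-n}(I(\Pi)\cup\{y\})$, conditions (K2) and (K3) give
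$$\pi(a)=\pi(b)\iff \phi^i(a)=\phi^j(b)\ \text{ for some } i,j\ge0 .$$
In this sense $X$ is the space of orbits of $\phi$. On $\sigma(E)$, which contains $\phi^n(Y\setminus\{y\})$ for large $n$, the contraction is bimeromorphically conjugate to $g$.

**Theorem 1.** *Suppose that some meromorphic mapping $B\setminus\{0\}\to X$ has an essential singularity. Then:*

*i) $X$ is of Kato type.*

*ii) The contraction can be chosen so that every meromorphic mapping $f:B\setminus\{0\}\to X$ with an essential singularity is, near the origin, of the form $f=\pi\circ G$, where $G:(\mathbb C^m,0)\to(Y,y)$ is holomorphic.*

*iii) There is an exact sequence $1\to\Lambda\to\pi_1(X)\to\mathbb Z\to0$ with $\Lambda$ finite, and the canonical bundle of $X$ is not pseudoeffective.*

Conversely, if $X$ is of Kato type and $Y$ is smooth at $y$, then $\pi$ itself has an essential singularity. Indeed, an extension of $\pi$ would lift to an extension of $\Pi$, and (K1) excludes this.

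### 1.2. The theorems of Levi and Hartogs

Set $k=m-1$ and $\mathcal A=\Delta^k\setminus\bar\Delta^k_r$, where $0<r<1$. Points of $\Delta\times\Delta^k$ are written as $(z,w)$.

**Theorem 2.** *Let $f:\Delta\times\mathcal A\to X$ be meromorphic. Suppose that $f(z,\cdot)$ extends meromorphically to $\Delta^k$ for all $z$ in a non-polar set. Then $f$ extends meromorphically to the complement of a closed discrete subset of $\Delta\times\Delta^k$. If $X$ is not of Kato type, then $f$ extends to the whole polydisk.*

**Corollary 1.** *Let $M$ be a connected Stein manifold of dimension $m$, and let $K\subset M$ be compact with connected complement. Every meromorphic mapping $M\setminus K\to X$ extends to $M$ minus a finite set. It extends to all of $M$ if $X$ is not of Kato type, if $\pi_1(X)$ is not an extension of $\mathbb Z$ by a finite group, or if $K_X$ is pseudoeffective.*

In particular, suppose that a meromorphic mapping from a neighborhood of $\mathbb S^{2m-1}$ to $X$ sends this sphere to a cycle not homologous to zero. Then $X$ is of Kato type, even if the mapping is far from injective.

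For $m\ge3$ there is also a non-linear version, in which a single graph suffices and no pinches occur.

**Corollary 2.** *Let $m\ge3$. Let $f:\Delta\times\mathcal A\to X$ and $\varphi:\Delta^k\to\Delta$ be holomorphic, with $\sup|\varphi|<1$. If $f(\varphi(w),w)$ extends holomorphically to $\Delta^k$, then the conclusions of Theorem 2 hold.*

### 1.3. Structure of the paper and notes

**1.** Our starting point is Ivashkovich's non-linear Levi theorem [Iv5], which extends a mapping to a pinched neighborhood of a curve. As explained in §4.3 of that paper, further extension depends on whether a Hartogs-type theorem holds for the target. It holds for compact Kähler targets [Iv1]. For compact holes it holds when the target has smaller dimension than the source [Ch].

**2.** The equidimensional case was treated for surfaces in [Iv3] and for threefolds by Ivashkovich and Shiffman [IS], who left higher dimensions open. The obstruction in these papers is homological: a small sphere around a singular point has an image not homologous to zero. The General Conjecture in [Iv4, §3.1] predicts that singularities strongly restrict the topology and complex structure of the target. Theorem 1 determines these restrictions in equal dimensions.

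To our knowledge, beyond surfaces the structure of $X$ was known only under extra assumptions on the mapping, as in Kato's theory of *embedded* spherical shells [Ka1]. See [Ka2] for strongly pseudoconvex hypersurfaces in surfaces. The recent preprint [Ne] concerns extension under a finite volume hypothesis, which we do not make.

**3.** Measuring slices with a Gauduchon metric, and the change of coordinates in §5.1, come from [Iv3, IS]. The Monge–Ampère argument of Lemma 3.2 adapts an idea of Chiose and Popovici [Ci, Po], which goes back to [DP].

Theorem 1 rests on two further steps. In section 3, an exponential weight makes the Gauduchon form strictly plurinegative on a cyclic cover, and this forces the lifted mapping to have finite valence. In section 4, the Remmert–Stein theorem, applied to the fibers of the lift, produces $Y$. Theorem 2 and the corollaries are proved in section 5, and section 6 contains examples.

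**4.** We do not prove that $\phi$ can be chosen generically injective on a full neighborhood of $y$. So we do not claim that $X$ contains an embedded global pseudoconvex shell. Remark 4.1 gives a case in which $\phi$ is an automorphism.

## 2. Volumes of Slices

### 2.1. Conventions

We set $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, and $\beta$ denotes $dd^c$ of the squared Euclidean norm. The graph of a meromorphic mapping is an irreducible analytic set which is proper and generically one-to-one over the source. Pull-backs of forms are integrated on a desingularization of the graph, where Stokes' formula applies. A meromorphic mapping from a normal space to a Stein space is holomorphic.

By [Ga] we may fix a Hermitian form $\omega$ on $X$ such that $\Omega=\omega^k$ satisfies $dd^c\Omega=0$. For every smooth function $u$,
$$d^cu\wedge d\Omega=-du\wedge d^c\Omega,\qquad dd^c(u\Omega)=dd^cu\wedge\Omega+2\,du\wedge d^c\Omega. \tag{2.1}$$
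The same identities hold for pull-backs of $\Omega$ to $m$-dimensional manifolds.

We use two extension theorems. In both, $P$ is a closed complete pluripolar subset of a complex manifold.

- **(E1)** (Bishop, El Mir; see [Ck, §18].) If a pure-dimensional analytic subset of the complement of $P$ has locally finite volume near $P$, then its closure is analytic.
- **(E2)** ([DEE].) If a positive $dd^c$-closed current $T$ on the complement of $P$ has locally finite mass near $P$, then its trivial extension satisfies $dd^c\tilde T\le0$.

### 2.2. Two lemmas

Let $D\subset\mathbb C$ be a disk and $U\subset D$ an open subset. Let $F$ be a meromorphic mapping from $(D\times\mathcal A)\cup(U\times\Delta^k)$ to a complex manifold $X'$, not necessarily compact. Denote by $Z_a$ the $k$-cycle cut on its graph by $z=a$. Fix a test function $\chi$ on $\Delta^k$ with $0\le\chi\le1$ and $\chi=1$ near $\bar\Delta^k_r$.

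**Lemma 2.1.** *Let $\Theta$ be a smooth positive $(k,k)$-form on $X'$ with $dd^c\Theta\le0$, and put $\mu(z)=\int_{Z_z}\chi\,\Theta$ for $z\in U$.*

*i) The cycles $Z_z$ depend continuously on $z$ as currents. This holds over $\Delta^k$ for $z\in U$, and over $\mathcal A$ for $z\in D$.*

*ii) There is a continuous function $v$ on $D$ such that $dd^c(\mu-v)=z_*(\chi\,F^*dd^c\Theta)\le0$ on $U$.*

*iii) If $D\setminus U$ is polar, then $\mu\in L^1_{loc}(D)$, and $\chi F^*dd^c\Theta$ has finite mass over $U\cap D'$ for every $D'\Subset D$.*

**Proof.** Let $L$ be a compact subset of the desingularized graph. There are $C,\alpha>0$ such that
$$\operatorname{vol}\big(L\cap\{|z-a|<s\}\big)\le Cs^\alpha\quad\text{for all } a \text{ and } s. \tag{2.2}$$
Indeed, $z$ is non-constant. Locally, $z-a$ is therefore a unit times a Weierstrass polynomial in one suitable coordinate, with coefficients depending on $a$ and the other coordinates. Integrating first in that coordinate gives (2.2).

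Consequently $a\mapsto\log|z-a|$ is continuous with values in $L^1_{loc}$. The Poincaré–Lelong formula gives i).

As a distribution, $\mu=z_*(\chi F^*\Theta)$. The form $dd^c(\chi F^*\Theta)-\chi F^*dd^c\Theta$ is supported over $D\times\operatorname{supp}d\chi\subset D\times\mathcal A$. Its push-forward is thus a signed measure $\lambda$ defined on all of $D$. By (2.2), $|\lambda|(\Delta(a,s))\le Cs^\alpha$ locally uniformly. Hence $\lambda=dd^cv$ with $v$ continuous, which proves ii).

The function $\mu-v$ is superharmonic on $U$ and locally bounded below in $D$. If $D\setminus U$ is polar, it extends to a superharmonic function on $D$. Such a function is locally integrable and has locally finite Riesz measure. This gives iii). $\square$

**Lemma 2.2.** *Let $X'=X$ and $D'\Subset D$. There is a constant $C$ such that*
$$\int_{Z_z}\chi\,(\omega+\beta)^k\le C\Big(1+\int_{Z_z}\chi\,\Omega\Big),\qquad z\in U\cap D'.$$

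**Proof.** Put $I_j=\int_{Z_z}\chi\,\omega^j\wedge\beta^{k-j}$. For $j<k$, Stokes' formula gives
$$\int_{Z_z}dd^c(\chi|w|^2)\wedge\omega^j\wedge\beta^{k-j-1}=\int_{Z_z}\chi|w|^2\,dd^c(\omega^j)\wedge\beta^{k-j-1}.$$
The left side differs from $I_j$ by an integral over $\operatorname{supp}d\chi$, which is uniformly bounded by Lemma 2.1 i). Since $X$ is compact, the forms $C\omega^{j+1}\pm dd^c(\omega^j)$ are strongly positive for large $C$. So the right side is at most $C'I_{j+1}$. Thus $I_j\le C''(1+I_{j+1})$, and we conclude by descending induction. $\square$

## 3. Lifting to a Cyclic Covering

In this section $W=\Delta^m$ and $A=S_1\times\dots\times S_m$, where the $S_i\subset\Delta$ are compact polar sets. The set $A$ is totally disconnected and complete pluripolar. We are given a meromorphic mapping $f:W'\setminus A\to X$, where $W'$ is a polydisk containing $\bar W$. For Theorem 1 the case $A=\{0\}$ suffices.

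### 3.1. Volume estimates

**Lemma 3.1.** *For $0\le j\le k$, the form $f^*\omega^j\wedge\beta^{m-j}$ has finite mass near $A$.*

**Proof.** We have $f^*\omega^j\wedge\beta^{m-j}=\sum_i dd^c|x_i|^2\wedge f^*\omega^j\wedge\beta^{k-j}$. For the $i$-th term take $z=x_i$, $U=\Delta\setminus S_i$ and $r$ close to $1$. Apply Fubini's theorem, Lemma 2.2, and Lemma 2.1 iii) with $\Theta=\Omega$. $\square$

In the volume of the graph, only $\int f^*\omega^m$ remains to be controlled. The form $d^c\Omega$ is closed, and we distinguish two cases according to its de Rham class.

**Lemma 3.2.** *If $d^c\Omega$ is exact, then $f$ extends meromorphically to $W$.*

**Proof.** The current $T=f^*\Omega$ is positive and $dd^c$-closed outside $A$, and it has finite mass near $A$. By (E2), $dd^c\tilde T$ is a non-positive measure supported on $A$.

Take a test function $0\le\rho\le1$ on $W$ which equals $1$ on an open set $N\supset A$. By (2.1), the total mass of this measure is
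$$\int dd^c\rho\wedge f^*\Omega=-\int d\rho\wedge f^*d^c\Omega=0 .$$
The last equality holds because $d^c\Omega$ is exact and $d\rho$ has compact support in $W\setminus A$. Hence $dd^c\tilde T=0$.

Let $0\le\theta\le1$ be any test function on $N\setminus(A\cup I(f))$, and put $V=\int\theta f^*\omega^m$. Let $\gamma$ be the Fubini–Study form of volume $1$ on $\mathbb P^m\supset W$. By Yau's theorem [Ya] there is a smooth function $u$ on $\mathbb P^m$ with $\max u=0$ and
$$\gamma_u:=\gamma+dd^cu>0,\qquad \gamma_u^m=\frac{\theta f^*\omega^m+\gamma^m}{V+1}.$$
The inequality of arithmetic and geometric means gives, pointwise,
$$\gamma_u\wedge f^*\omega^{m-1}\ge(V+1)^{-1/m}\,\theta^{1/m}f^*\omega^m\ge (V+1)^{-1/m}\,\theta\, f^*\omega^m.$$
Therefore
$$\frac{V}{(V+1)^{1/m}}\le\int\rho\,\gamma_u\wedge\tilde T=\int\rho\,\gamma\wedge\tilde T+\langle dd^c(\rho\tilde T),u\rangle. \tag{3.1}$$

The current $dd^c(\rho\tilde T)$ vanishes on $N$. It is thus the push-forward of a fixed smooth form with compact support on the desingularized graph over $W\setminus A$.

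The normalized $\gamma$-plurisubharmonic functions are bounded in $L^1(\mathbb P^m)$. So no sequence of their pull-backs to this connected manifold tends to $-\infty$ locally uniformly. By the compactness theorem for plurisubharmonic functions, these pull-backs are bounded in $L^1_{loc}$.

The right side of (3.1) is therefore bounded independently of $\theta$. Since $m\ge2$, so is $V$. Together with Lemma 3.1, this shows that the graph has finite volume near $A\times X$. By (E1) its closure is analytic, and it is the graph of the required extension. $\square$

**Lemma 3.3.** *If $d^c\Omega$ is not exact, there exist a connected infinite cyclic covering $\hat X\to X$ with generator $g$, a smooth function $\tau$ on $\hat X$ with $\tau\circ g=\tau-1$, and constants $\varepsilon,c>0$ such that*
$$dd^c(e^{\varepsilon\tau}\Omega)\le-c\,e^{\varepsilon\tau}\omega^m. \tag{3.2}$$

**Proof.** By Poincaré duality there is a closed $1$-form $\vartheta$, representing a primitive integral class, with $\int_X\vartheta\wedge d^c\Omega<0$. On the associated covering we have $\vartheta=d\tau$, and $\tau\circ g=\tau-1$ for one of the two generators.

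By (2.1) the form $dd^c(\tau\Omega)$ descends to $X$. Also $\int_Xdd^c\tau\wedge\Omega=-\int_X\vartheta\wedge d^c\Omega$. Hence
$$\int_Xdd^c(\tau\Omega)=\int_X\vartheta\wedge d^c\Omega<0 .$$

The operator $u\mapsto dd^c(u\Omega)$ on $X$ is elliptic. Its adjoint $u\mapsto dd^cu\wedge\Omega$ has only the constants in its kernel, by the maximum principle. So its image consists of all top-degree forms with integral zero. After adding to $\tau$ a function on $X$, we may assume that $dd^c(\tau\Omega)=-a\,\omega^m$ with a constant $a>0$. Then
$$dd^c(e^{\varepsilon\tau}\Omega)=\varepsilon e^{\varepsilon\tau}\big(-a\,\omega^m+\varepsilon\,d\tau\wedge d^c\tau\wedge\Omega\big),$$
and (3.2) holds for small $\varepsilon$. $\square$

We fix $\hat X$, $g$ and $\tau$ once and for all. They do not depend on $f$. The function $\tau$ is proper and tends to $-\infty$ at the end $e$.

### 3.2. The lift has finite valence

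**Proposition 3.4.** *Suppose that $f$ does not extend to $W$. Then $d^c\Omega$ is not exact, and $f$ lifts to a meromorphic mapping $F:W'\setminus A\to\hat X$. The closure $\Gamma$ of the graph of $F$ in $W\times\hat X$ is analytic and has the following properties.*

*i) $\tau$ is bounded above on $\Gamma$.*

*ii) Over some connected open neighborhood $E_0$ of $e$, the projection $q:\Gamma\to\hat X$ is a branched covering of finite degree $d\ge1$.*

*iii) The corresponding holomorphic map $\sigma_0:E_0\to\operatorname{Sym}^dW$ has a limit $\{a_1,\dots,a_d\}$ at $e$, where $a_i\in A$. The mapping $f$ extends to $W\setminus\{a_1,\dots,a_d\}$.*

**Proof.** The first assertion follows from Lemma 3.2.

*Step 1. Lifting.* A loop in $W'\setminus A$ can be moved off the closed pluripolar set $\{x_1\in S_1\}$. It can then be moved into a disk $\{(x_2,\dots,x_m)=\mathrm{const}\}$ disjoint from $A$. So $W'\setminus A$ is simply connected. Removing $I(f)$, which has codimension at least two, does not change this. Hence the desingularized graph is simply connected, and $f$ lifts to a meromorphic mapping $F$.

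*Step 2. The closure is analytic.* Apply Lemma 2.1 iii) to $F$ and $\Theta=e^{\varepsilon\tau}\Omega$. By (3.2),
$$\int_{W\setminus A}e^{\varepsilon\tau\circ F}\,F^*\omega^m<\infty. \tag{3.3}$$
Together with Lemma 3.1, this shows that the graph of $F$ has locally finite volume in $W'\times\hat X$. By (E1) its closure is an irreducible analytic set of dimension $m$.

*Step 3. The two ends.* The full image $K$ of $\partial W$ under $F$ is compact. Let $E_0$ and $E_+$ be the components of $\hat X\setminus K$ which are neighborhoods of $e$ and of the other end, respectively.

Over each of them, $q:\Gamma\to\hat X$ is proper. Its fibers are compact analytic subsets of $W$, hence finite. So over each of these components, $\Gamma$ is either empty or a finite branched covering.

The set $E_+$ contains $\{\tau>t\}$ for some $t$, so $\int_{E_+}e^{\varepsilon\tau}\omega^m=\infty$. The part of $\Gamma$ over $A$ has measure zero in $\Gamma$. Therefore (3.3) forces $\Gamma$ to be empty over $E_+$, which proves i).

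If $\Gamma$ were empty over $E_0$ as well, it would be proper over $W$, and $f$ would extend. This proves ii).

*Step 4. The limit.* The graph of $F$ over a compact subset of $\bar W\setminus A$ is compact. So the cluster set of $\sigma_0$ at $e$ lies in $\operatorname{Sym}^dA$, which is totally disconnected. This cluster set is connected, because $e$ has a basis of connected neighborhoods. Hence it is a single point $\{a_1,\dots,a_d\}$.

By i), if a sequence $(w_j,x_j)\in\Gamma$ has $x_j$ leaving every compact set, then $x_j\to e$. The points $w_j$ then accumulate only at the $a_i$. Thus $\Gamma$ is proper over $W\setminus\{a_1,\dots,a_d\}$, and there it is the graph of an extension of $F$. $\square$

## 4. Construction of the Contraction

We now prove Theorem 1. Let $f$ have an essential singularity at $0$. After rescaling, apply Proposition 3.4 with $A=\{0\}$. Then $\sigma_0(x)\to\{0,\dots,0\}$ as $x\to e$.

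### 4.1. Proof of Theorem 1 i)

Choose $t$ so large that $\{\tau<-t\}\subset E_0$ and $\sigma_0$ maps this set into $\operatorname{Sym}^d(\frac12W)$. Let $E$ be the component of $\{\tau<-t\}$ which is a neighborhood of $e$. Then $g(E)\subset E$. By Proposition 3.4 i), there is $J\ge1$ with $g^J(q(\Gamma))\subset E$.

Put $P=(\operatorname{Sym}^dW)^J$. This is a Stein space. Let $o\in P$ be the point all of whose entries are $0$. Define
$$s=(\sigma_0,\ \sigma_0\circ g,\ \dots,\ \sigma_0\circ g^{J-1}):E\to P .$$
Then $s(x)\to o$ as $x\to e$. The map $s$ need not be proper over $P\setminus\{o\}$, and its image need not be analytic. We first show that the image lies in an analytic set of dimension $m$.

*Step 1. A correspondence.* Consider the analytic set
$$\Sigma'=\{(\xi_0,\dots,\xi_{J-1};x)\in P\times\hat X:\ (w,g^ix)\in\Gamma\ \text{ for all } i \text{ and all } w\in\xi_i\}.$$
Over $E$ it is proper and finite, and the graph of $s$ is one of its irreducible components there. Let $\Sigma$ be the irreducible component of $\Sigma'$ containing this graph. It has dimension $m$.

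We claim that *over $E$ the set $\Sigma$ coincides with the graph of $s$.* On a dense Zariski open subset of $\Sigma$, each $\xi_i$ consists of $d$ distinct points. Over $g^ix\in E$, the set $\Gamma$ has at most $d$ points. So at such a point of $\Sigma$ with $x\in E$ we must have $\xi_i=\sigma_0(g^ix)$. The claim follows by continuity.

*Step 2. The space $Y$.* On $\Sigma$ we have $x\in q(\Gamma)$, so $\tau(x)$ is bounded above. If $x$ leaves every compact set along a sequence in $\Sigma$, then $x\to e$. By Step 1, $\xi=s(x)\to o$ along that sequence. Hence the projection $\Sigma\to P$ is proper over $P\setminus\{o\}$.

This projection is generically one-to-one. Indeed, $x=F(w)$ whenever $\xi_0$ contains a point $w\notin I(F)\cup\{0\}$, and this holds at a generic point of $\Sigma$.

By Remmert's theorem, the image of $\Sigma$ in $P\setminus\{o\}$ is an irreducible analytic set of dimension $m$. By the Remmert–Stein theorem, its closure $Y_0$ is analytic in $P$. Let $Y\to Y_0$ be the normalization. Then $Y$ is irreducible, normal and Stein.

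The map $s$ has generic rank $m$, so it lifts to a holomorphic map $\sigma:E\to Y$. The cluster set of $\sigma$ at $e$ is a connected subset of the finite fiber over $o$. It is therefore a single point $y$.

The normalization of $\Sigma$ maps finitely to $Y\times\hat X$. Its image is an irreducible analytic set, which over $E$ is the graph of $\sigma$. By the argument above, this set is proper and generically one-to-one over $Y\setminus\{y\}$. So it is the graph of a meromorphic mapping
$$\Pi:Y\setminus\{y\}\to\hat X,$$
with values in $q(\Gamma)$. Condition (K1) holds by construction.

*Step 3. The map $\phi$.* By the choice of $J$, the composition $h=\sigma_0\circ g^J\circ\Pi$ is defined on all of $Y\setminus\{y\}$. It is meromorphic, with values in a compact subset of the Stein space $\operatorname{Sym}^dW$. Since $Y$ is normal, $h$ is holomorphic and extends across $y$.

Regard $\xi_0,\dots,\xi_{J-1}$ as holomorphic maps on $Y$, and set
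$$\phi_0=(\xi_1,\dots,\xi_{J-1},h):Y\to P .$$
Then $\phi_0\circ\sigma=s\circ g$ on $E$. The set $\sigma(E)$ has interior points and $Y$ is irreducible. Hence $\phi_0(Y)\subset Y_0$, and $\phi_0$ has generic rank $m$. It therefore lifts to a holomorphic map $\phi:Y\to Y$ with
$$\phi\circ\sigma=\sigma\circ g .$$

For $n\ge J$, the map $g^n\circ\Pi$ takes its values in $E$. The identities in (K2) and (K3) hold at generic points of $\sigma(E)$, and hence everywhere.

Finally, $\tau$ is bounded above on the image of $\Pi$, so $g^n\circ\Pi\to e$ uniformly. By (K1) and (K3), $\phi^n\to y$ uniformly. Thus $(Y,y,\phi)$ is a contraction, and $X$ is of Kato type. $\square$

### 4.2. Proof of Theorem 1 ii) and iii)

Let $f'$ be any mapping with an essential singularity at $0$. By Proposition 3.4, near $0$ it lifts to a mapping $F'$ of rank $m$ into the same covering $\hat X$, and $\tau\circ F'$ is bounded above.

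For large $n$, the composition $G=\sigma\circ g^n\circ F'$ is defined on a punctured neighborhood of $0$ and has relatively compact image in $Y$. It is therefore holomorphic and extends to $0$. By (K1), $\Pi\circ G=g^n\circ F'$, so $f'=\pi\circ G$. There are points $w_j\to0$ with $F'(w_j)\to e$, whence $G(0)=y$. This proves ii).

To prove iii), we return to $F$. The set $W^0=W\setminus(I(F)\cup\{0\})$ is simply connected. Remove from $E_0$ a proper analytic subset so that, over the remaining set $E^0$, the map $F|_{W^0}$ is an unramified covering of degree $d$.

A connected component of this covering defines a subgroup of index at most $d$ in $\pi_1(E^0)$. This subgroup has trivial image in $\pi_1(\hat X)$, because its loops come from $W^0$. The map $\pi_1(E^0)\to\pi_1(E_0)$ is onto. So the image of $\pi_1(E_0)$ in $\pi_1(\hat X)$ has at most $d$ elements.

Any $d+1$ loops in $\hat X$ with a common base point are carried into $E_0$ by a power of $g$. Hence two of them are homotopic. Thus $\Lambda=\pi_1(\hat X)$ has order at most $d$.

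Suppose now that $K_X$ is pseudoeffective. Then $X$ carries a non-zero measure $\mathbf m$ whose density in local coordinates is $e^{\psi}$, with $\psi$ plurisubharmonic. The logarithm of the density of $f^*\mathbf m$ is plurisubharmonic on $W^0$. It extends across $I(F)\cup\{0\}$, which has codimension at least two. So $f^*\mathbf m$ has finite mass near $0$.

On the other hand, the image under $F$ of any punctured neighborhood of $0$ covers a neighborhood of $e$, up to a null set. That neighborhood contains infinitely many translates of a fundamental domain, so the mass is infinite. This contradiction completes the proof of Theorem 1. $\square$

**Remark 4.1.** Suppose that $f$ is singular along every curve through $0$. By this we mean that $f\circ\gamma$ does not extend to $0$ for any holomorphic germ $\gamma:(\mathbb C,0)\to(\mathbb C^m,0)$ with image not contained in $I(f)\cup\{0\}$. Then $\phi$ is an automorphism of the germ $(Y,y)$, as in the case of a Hopf manifold.

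Indeed, $\Gamma$ has no point over $0$, since a generic curve in $\Gamma$ through such a point would give a germ $\gamma$. So $y\notin\sigma(E)$, and (K3) gives $\phi^{-1}(y)=\{y\}$. Hence $\phi$ is finite and open at $y$, and $\sigma(E)$ contains a punctured neighborhood of $y$. There $\phi$ is generically injective. By normality, it is an isomorphism of germs.

## 5. Extension Theorems

### 5.1. Proof of Theorem 2

We use the following case of Ivashkovich's Rothstein-type theorem for arbitrary targets [Iv2, §§2.4–2.5].

- **(R)** Let $D$ be a disk and let $f:D\times\mathcal A\to X$ be meromorphic. There is a polar set $P\subset D$ with the following property. If $z\notin P$ and $f(z,\cdot)$ extends meromorphically to $\Delta^k$, then $f$ extends meromorphically to $D_z\times\Delta^k$ for some neighborhood $D_z$ of $z$.

*Step 1. Extension outside a polar set of slices.* Let $U\subset\Delta$ be the largest open set such that $f$ extends to $U\times\Delta^k$. It is non-empty by (R). Apply Lemma 2.1 with $\Theta=\Omega$. The function $h=\mu-v$ is harmonic on $U$ and locally bounded below in $\Delta$.

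Suppose that $z_j\in U$ tend to $z_0\in\Delta\setminus U$ and that $h(z_j)$ is bounded. By Lemmas 2.1 and 2.2, the cycles $Z_{z_j}$ have locally bounded volume. By Bishop's theorem, a subsequence converges to a $k$-cycle in $\Delta^k\times X$, which equals $Z_{z_0}$ over $\mathcal A$.

The irreducible component of the limit that contains the graph of $f(z_0,\cdot)$ is proper and generically one-to-one over $\Delta^k$. So $f(z_0,\cdot)$ extends, and (R) shows that $z_0\in P$. Thus $h\to+\infty$ at every point of $(\partial U\cap\Delta)\setminus P$.

Take a subharmonic function $p\not\equiv-\infty$ with $p=-\infty$ on $P$. The function equal to $p-h$ on $U$ and to $-\infty$ elsewhere is upper semicontinuous on $\Delta$, and hence subharmonic. Therefore $S_0=\Delta\setminus U$ is polar.

*Step 2. Other directions.* Let $a=(z_0,w_0)$ with $z_0\in S_0$. Choose a disk $D\Subset\Delta$ centered at $z_0$ whose boundary misses $S_0$. Put $\ell_0=z$, and $\ell_i=z+\delta w_i$ for $1\le i\le k$.

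For small $\delta$, the mapping $f$ is defined on $\{\ell_i\in D,\ w\in\mathcal A\}$. It is also defined on the whole slices $\{\ell_i=c\}$ for $c$ near $\partial D$. Step 1, applied in the coordinates $(\ell_i,w)$, extends $f$ to $\{\ell_i\in D\setminus S_i,\ w\in\Delta^k\}$, where $S_i$ is closed and polar.

These extensions agree on the convex neighborhood $Q=\{w\in\Delta^k,\ \ell_0,\dots,\ell_k\in D\}$ of $a$, because closed pluripolar sets do not disconnect it. So, in the coordinates $\ell$, the mapping $f$ extends to $Q\setminus(S_0\times\dots\times S_k)$.

Choose a polydisk around $a$, relatively compact in $Q$, whose $i$-th boundary circle misses $S_i$ for each $i$. By Proposition 3.4, $f$ extends to this polydisk minus a finite set.

These local extensions agree with $f$ on a dense set, so they glue together. If a non-removable point remains, Theorem 1 applies. $\square$

### 5.2. Proof of Corollary 1

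Call a mapping *almost meromorphic* if it is meromorphic outside a closed discrete set. The identity theorem holds for such mappings.

Let $\rho$ be a strictly plurisubharmonic Morse exhaustion of $M$ with distinct critical values. The given mapping $f$ is defined on $\{\rho>c_1\}$ for some $c_1$. Every component of $\{\rho>c\}$ is unbounded, by the maximum principle. So an extension to $\{\rho>c\}$ is unique when it exists, and the set of $c$ for which there is an almost meromorphic extension is closed.

To show that this set is open, it suffices to extend $f$ from $\{\rho>c\}$ to a neighborhood of each point $a$ with $\rho(a)=c$. The local extension must agree with $f$ on the part of that neighborhood where $\rho>c$. Such extensions fit together near the compact level set, since $\{\rho>c\}$ accumulates at each of its points.

*Regular points.* In suitable coordinates $(z,w)$ centered at $a$, the function $\rho-c$ equals $\operatorname{Re}z$ plus a positive Hermitian form, up to terms of higher order. Choose a small polydisk around $a$, thin in the $z$-direction, whose ring part lies in $\{\rho>c\}$ and contains no singular point of $f$.

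All but countably many of its slices with $\operatorname{Re}z>0$ lie in the domain of meromorphy of $f$. Theorem 2 gives an almost meromorphic extension to the polydisk. It agrees with $f$ wherever $\rho>c$, because in each slice every component of $\{\rho>c\}$ reaches the ring.

*Critical points.* In real Morse coordinates $\rho=c+|u|^2-|v|^2$, where $u$ has at least $m\ge2$ components. Put $\rho'=\rho+\delta\theta u_1$. Here $\theta\ge0$ is a test function with small support, equal to $1$ near $a$, and $\delta>0$ is small.

The function $\rho'$ is strictly plurisubharmonic, and its only critical point near $a$ has value $c-\delta^2/4$. Fix a small $\eta>0$ first, and then choose $\theta$ and $\delta$ so that $\rho,\rho'<c+\eta$ on $\operatorname{supp}\theta$. Then $\{\rho'>c+\eta\}=\{\rho>c+\eta\}$, and $\rho'$ has no critical value in $[c,c+\eta]$.

By the regular case, $f$ extends from this set to a neighborhood of $\{\rho'\ge c\}$, which contains $a$. The new extension agrees with the old one along the positive $u_1$-axis, where $\rho'\ge\rho>c$. Hence they agree near $a$ on the connected set $\{|u|>|v|\}$.

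We obtain an almost meromorphic mapping on $M$. It agrees with $f$ on the connected set $M\setminus K$. Its singular points lie in $K$ and are therefore finite in number. The remaining assertions follow from Theorem 1. $\square$

### 5.3. Proof of Corollary 2

The extension of $f$ along $z=\varphi(w)$ has as its graph a Stein submanifold of $\Delta\times\Delta^k\times X$. By [Si], this submanifold has a Stein neighborhood.

Over a compact shell in $\mathcal A$, and for $|z-\varphi(w)|$ small, the graph of $f$ lies in this neighborhood. Since $k\ge2$, the classical Hartogs theorem extends $f$ along all graphs $z=\varphi(w)+c$ with $|c|$ small.

Fix $\delta>0$ with $\sup|\varphi|+2\delta<1$, and let $t\in[0,1]$. Suppose that $f$ extends along $z=t\varphi+c$ for a non-polar set of $c$ with $|c|<\delta$. Theorem 2, in the coordinates $(z-t\varphi,w)$, extends $f$ to $\{|z-t\varphi|<2\delta\}$ minus a discrete set. So the same supposition holds for every $t'\in[0,1]$ with $|t'-t|<\delta$.

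Starting from $t=1$, we reach $t=0$ in finitely many steps. We then apply Theorem 2 once more. $\square$

## 6. Examples

**Example 1 (Kato manifolds).** Let $b:\hat B\to B$ be a composition of blow-ups over the origin, and let $\iota:\bar B\to\hat B$ be a holomorphic embedding such that $\phi=b\circ\iota$ fixes $0$. Gluing the two boundary components of $\hat B\setminus\iota(B)$ gives a Kato manifold [Ka1].

It satisfies Definition 1 with $Y=B$. The set $E$ is the corresponding infinite blow-up of $B$, the map $\sigma$ is the blow-down, and $\Pi=\sigma^{-1}$.

The threefold of [Iv2, §1] arises similarly from the contraction $(w_1w_2,\ w_1w_2^2w_3,\ w_1w_2w_3)$. It admits an essential singularity but, as noted there, contains no global spherical shell. Thus Theorem 1 cannot be stated in terms of Kato's original class.

**Example 2 (singular $Y$).** Let $\Lambda\subset U(m)$ be a non-trivial finite group acting freely on the sphere. Put $X=(\mathbb C^m\setminus\{0\})/(\Lambda\times2^{\mathbb Z})$. The projection has an essential singularity, and $\pi_1(X)=\Lambda\times\mathbb Z$. One can take for $Y$ the quotient of a ball by $\Lambda$.

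No smooth $Y$ is possible. Otherwise $\Pi$ would be generically one-to-one from $\sigma(E)$, a subset of a ball, onto $E$, and the argument of §4.2 would make $\hat X$ simply connected. So both the singularities of $Y$ and the finite group in Theorem 1 are needed.

**Example 3 (the dimensions).** The Calabi–Eckmann manifold $\mathbb S^{2m-1}\times\mathbb S^3$ has dimension $m+1$ and is simply connected. It contains a Hopf manifold of dimension $m$, and so it receives an essential singularity from the punctured $m$-ball. Thus Theorem 1 fails as soon as the target has larger dimension than the source. For $m=1$ it fails because of $e^{1/z}$.
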